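\documentclass[11pt]{article}

\usepackage{amsmath, amssymb}
\usepackage{booktabs}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{cor}[dfn]{Corollary}

\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$\medskip}
\newenvironment{prfn}[1]{\noindent {\it Proof of #1} \ }{\hfill $\Box$\medskip}

\DeclareMathOperator{\res}{res}

\begin{document}

\title{On a Lax representation for the Dubrovin--Zhang hierarchies}
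\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-12mm}

\begin{abstract}
We attach a wave function to a cohomological field theory and a solution of its open WDVV equations, and prove that it obeys scalar linear evolution equations whose coefficients are differential polynomials. For a semisimple theory these equations remain regular at the admissible critical points of the superpotential. Consequently the Dubrovin--Zhang hierarchy has a Lax representation, with a Lax operator that deforms the Landau--Ginzburg superpotential. A residue of the wave function gives an open partition function that satisfies the same linear equations in all genera. Such equations had been obtained by Brauer and Buryak up to genus one.
\end{abstract}

\tableofcontents

\section{Introduction}

The Dubrovin--Zhang hierarchy of a cohomological field theory (CohFT) was constructed in~\cite{DZ} as a system of evolutionary PDEs that has the partition function of the theory as a tau-function. In the best understood examples it is a Lax hierarchy. One obtains the KdV hierarchy for the point~\cite{K,W}, the Gelfand--Dickey hierarchies for Witten's $r$-spin classes~\cite{FSZ}, Toda type hierarchies for $\mathbb P^1$ and its orbifolds~\cite{CDZ,MT}, and the fractional Volterra hierarchy for certain cubic Hodge integrals~\cite{LYZZ}. These Lax operators were found one at a time. The problem considered here is to construct a Lax operator from an arbitrary CohFT.

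Open intersection theory indicates where to look. Buryak~\cite{B1,B2} showed that the open partition function of the point solves the linear problem of the KdV hierarchy and is a residue of the KdV wave function; see~\cite{BeY,BCT} for the $r$-spin case. Brauer and Buryak~\cite{BrBu} started from an arbitrary solution of the open WDVV equations~\cite{HS,BaBu}. They proved that, up to genus one, the exponential of the open descendant potential satisfies linear evolution equations, and they put forward the expectation that this persists in all genera and leads to a Lax description of the Dubrovin--Zhang hierarchy. Open potentials in all genera were later constructed in the semisimple case by Alexandrov, Basalaev and Buryak~\cite{ABB}. To our knowledge, linear equations beyond genus one have been available only in examples such as those above. We obtain them in all genera.

Our starting point is the treatment of the Burgers--KdV hierarchy by Yang and Zhou~\cite{YZ}. There every open extension of a KdV tau-function is written as the residue, against one series $g(z)$, of a vertex operator applied to the tau-function. The resulting operator is reduced to a standard one by conjugation with an exponential, and a linear constraint on the tau-function is turned into a derivative in the spectral parameter. We use these steps in the opposite direction: we write down the vertex operator first and extract the unknown Lax operator from it. The conjugating exponentials now belong to Givental's group, whose action on vertex operators was computed in~\cite{G2}. To follow the Lax operator through the conjugation we adapt the deformation method of Buryak, Posthuma and Shadrin~\cite{BPS}.

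Consider a CohFT with unit $e_1$ on a space $V$ with basis $e_1,\dots,e_N$ and metric $\eta$. Let
\[
F=\sum_{g\geq0}\e^{2g}\mathcal F_g(t),\qquad \tau=e^{F/\e^2}
\]
be its potential and its partition function, in the variables $t^\alpha_a$, $1\le\alpha\le N$, $a\geq0$. We add boundary variables $t^0_a=s_a$, $a\ge0$, on which $F$ does not depend. A Latin index $i$ denotes a pair $(\alpha,a)$, called \emph{closed}, or a pair $(0,a)$, called \emph{boundary}. We write $i^+$ for the pair with $a$ replaced by $a+1$. A Greek index $\alpha$ also stands for $(\alpha,0)$, and repeated Greek indices are summed from $1$ to $N$. Put
\[
x=t^1_0,\quad s=s_0,\quad \p_i=\p/\p t^i,\quad D_i=\e\p_i,\quad F_i=\p_iF,\quad F_{ij}=\p_i\p_jF,\quad w^\alpha=\eta^{\alpha\mu}F_{1\mu}.
\]

Let $\cR$ be the ring of polynomials in $w^\alpha_k$, $k\geq0$, completed with respect to the \emph{weight} $\operatorname{wt}w^\alpha_k=k+2$. The \emph{differential degree} of $w^\alpha_k$ is $k$. Let $b\mapsto b'$ be the derivation with $(w^\alpha_k)'=w^\alpha_{k+1}$, and let
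\[
\cD=\Bigl\{\sum_{k\geq0}b_kD^k \Bigm| b_k\in\cR\Bigr\},\qquad D\circ b=bD+b',\qquad \operatorname{wt}D=1 .
\]
The \emph{symbol} $\sigma(B)\in\CC[[w,p]]$ of $B\in\cD$ is obtained by replacing $D$ by $p$ and $w_k$, $k\geq1$, by zero. We evaluate these objects by
\beq\label{eval}
w^\alpha_k\mapsto(\e\p_x)^kw^\alpha,\qquad D\mapsto\e\p_x .
\eeq
Thus $\cR$ is the usual ring of $\e$-series of differential polynomials of total degree zero. There exist $\Omega_{ij}\in\cR$ with
\beq\label{omega}
F_{ij}=\Omega_{ij}.
\eeq
This was proved in~\cite{BPS} for semisimple theories and in~\cite{BS,BSS} in general. The Dubrovin--Zhang hierarchy is the family of continuous derivations $\delta_i$ of $\cR$ that commute with $b\mapsto b'$ and satisfy $\delta_iw^\alpha=\eta^{\alpha\mu}\Omega_{i\mu}'$. After evaluation, $\delta_i$ becomes $D_i$. We let $\delta_i$ act on $\cD$ coefficientwise.

A \emph{spectral datum} is a covector $f=(f_1,\dots,f_N)$ with $f_\alpha\in z\CC[[z]]$ and $\frac{df_1}{dz}(0)\neq0$, together with one of the two choices
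\[
\lambda=z\quad\text{(\emph{regular} datum)},\qquad \lambda=z^2/2\quad\text{(\emph{ramified} datum)}.
\]
Let $\p_\lambda^{-1}$ be the antiderivative vanishing at $z=0$, and set
\beq\label{xikappa}
\xi_{\alpha,a}=\p_\lambda^{-a}f_\alpha,\qquad \xi_{0,a}=\frac{\lambda^{a+1}}{(a+1)!},\qquad
\kappa^{\alpha,a}=\eta^{\alpha\beta}(-\p_\lambda)^{a+1}f_\beta,\qquad \kappa^{0,a}=0 .
\eeq
The \emph{wave function} of the datum is
\beq\label{psi}
\psi=\exp\Bigl(\frac1\e\sum_i\xi_it^i\Bigr)\,\frac{\tau(t+\e\kappa)}{\tau(t)} .
\eeq
We look for operators $B_i\in\cD$, independent of $z$, such that
\beq\label{lin}
D_i\psi=B_i\psi\qquad\text{for all } i .
\eeq
The operator $L:=B_{0,0}$ then satisfies $L\psi=\lambda\psi$. The regular case requires little more than~\eqref{omega}.

\begin{prp}\label{prp-reg}
For any CohFT and any regular datum there exist unique $B_i\in\cD$ satisfying~\eqref{lin}.
\end{prp}

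For a ramified datum the shifts $\kappa^{\alpha,a}$ have poles of growing order at $z=0$, and solving~\eqref{lin} order by order in $\e$ produces poles of growing order in $p$. These poles have to cancel. Suppose that the CohFT is semisimple. By the Givental--Teleman theorem~\cite{G1,T} it is obtained from its topological part by the action of a symplectic series $R(\zeta)$; our conventions are fixed in Section~\ref{sec2}. Write $R(\zeta)^{-1}=\sum_{\ell\ge0}\widetilde R_\ell\zeta^\ell$. We call a ramified datum \emph{admissible} if its odd part in $z$ is
\beq\label{adm}
f^{\rm odd}_\alpha=\sum_{\ell\geq0}\eta\bigl(\phi,\widetilde R_\ell\,e_\alpha\bigr)\,\frac{z^{2\ell+1}}{(2\ell+1)!!},
\eeq
where $\phi\in V$ is a multiple of a primitive idempotent and $\eta(\phi,\phi)=1$. The even part of $f$ is unrestricted. Our main result is the following.

\begin{thm}\label{thm-main}
For any semisimple CohFT and any admissible ramified datum there exist unique $B_i\in\cD$ satisfying~\eqref{lin}.
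\end{thm}

\begin{cor}\label{cor-lax}
The operators of Proposition~\ref{prp-reg} and of Theorem~\ref{thm-main} satisfy
\beq\label{lax}
\delta_iL=[B_i,L],\qquad \delta_iB_j-\delta_jB_i=[B_i,B_j].
\eeq
If $f_1,\dots,f_N$ are linearly independent, then the first equation determines $\delta_i$; that is, the Lax equations are equivalent to the Dubrovin--Zhang hierarchy. Every CohFT has a regular datum with this property, and every semisimple CohFT has an admissible ramified one.
\end{cor}

We turn to the open theory. Let $c^\gamma_{\alpha\beta}(v)$ be the structure constants of the Frobenius manifold of the CohFT. Let $F^o\in\CC[[v^1,\dots,v^N,p]]$ be a solution of the open WDVV equations with $\p F^o/\p v^1=p$ and with no constant or linear terms. We call $W=\p F^o/\p p$ the \emph{superpotential}, and denote derivatives of $W$ by subscripts. Of the open WDVV equations we shall need only
\beq\label{owdvv}
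W_\alpha W_\beta-c^\gamma_{\alpha\beta}W_\gamma=W_p\,\frac{\p^2F^o}{\p v^\alpha\p v^\beta}.
\eeq
If $W(0,p)$ vanishes to order one or two at $p=0$, choose a coordinate $z$ in which $W(0,p)$ equals $z$ or $z^2/2$. Then $f_\alpha=(\p F^o/\p v^\alpha)(0,p)$ is a spectral datum, which we call the datum of $F^o$.

\begin{thm}\label{thm-open}
Suppose that the datum of $F^o$ is regular, or that the CohFT is semisimple and the datum is ramified and admissible. Then $\sigma(L)=W$ and $\sigma(B_\alpha)=\p F^o/\p v^\alpha$. There is a unique $\mathsf g\in\CC[z^{-1}][[\e]]$ for which
\beq\label{residue}
\Psi=\res_{z=0}\ \mathsf g(z)\,\frac{\psi}{\psi|_{t=0}}\,\frac{dz}z
\eeq
equals $1$ on the $x$-axis. This function satisfies $D_i\Psi=B_i\Psi$ for all $i$, and it has the form $\Psi=e^{G/\e}$ with $G=\sum_{n\ge0}\e^nG_n(t)$. The restriction of $G_0$ to $t^*_{\geq1}=0$ is $F^o(t^1_0,\dots,t^N_0,s)$. Moreover, the open string equation and the open topological recursion relations in genera $0$ and $1$ hold:
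\begin{align}
\p_xG&=\sum_it^{i^+}\p_iG+s,\label{ostring}\\
d\,\p_{i^+}G_0&=\p_i\p_\mu\mathcal F_0\,\eta^{\mu\nu}\,d\,\p_\nu G_0+\p_iG_0\;d\,\p_sG_0,\label{trr0}\\
\p_{i^+}G_1&=\p_i\p_\mu\mathcal F_0\,\eta^{\mu\nu}\,\p_\nu G_1+\p_iG_0\;\p_sG_1+\tfrac12\,\p_i\p_sG_0 .\label{trr1}
\end{align}
\end{thm}

Theorem~\ref{thm-open} gives the all-genus linear equations expected in~\cite{BrBu} for every solution with $W_p(0)\ne0$. This includes all the semisimple solutions in the sense of~\cite{ABB}, because multiplication by $\p_p$ is nilpotent when $W_p=0$. The theorem also covers the admissible critical points, such as the base point of $F^o=v^1p+p^3/6$. Every solution of~\eqref{trr1} can be reached, see Remark~\ref{rmk-gauge}.

In the conformal case admissibility reduces to a single scalar condition, and the formal operators at different points fit together. Let $M\subset V$ be a domain with a conformal Frobenius structure of charge $d$ and Euler field $E=\sum_\alpha\bigl((1-q_\alpha)v^\alpha+r^\alpha\bigr)\p/\p v^\alpha$. Assume that the operator $\cU$ of multiplication by $E$ has simple spectrum everywhere. Each point of $M$ then carries a homogeneous CohFT~\cite{G1,T}. Let $F^o$ be a holomorphic solution of the open WDVV equations on an open set $U\subset M\times\CC$, with $\p F^o/\p v^1=p$. Assume that it is homogeneous as in~\cite{BaBu}: for some constant $r^0$,
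\beq\label{homog}
\widetilde EF^o-\tfrac{3-d}2F^o\ \text{ is affine-linear},\qquad \widetilde E:=E+\bigl(\tfrac{1-d}2\,p+r^0\bigr)\p_p .
\eeq

\begin{thm}\label{thm-global}
Suppose that
\beq\label{norm}
W_{pp}=\eta^{\alpha\beta}W_\alpha W_\beta\quad\text{at every point where } W_p=0 .
\eeq
Then at each $(v_0,p_0)\in U$ Theorem~\ref{thm-open} applies to the CohFT at $v_0$ and to the Taylor series of $F^o$ with its affine part removed. The resulting operators $W(v_0,p_0)+L$ are the Taylor expansions at $(w,p)=(v_0,p_0)$ of one series
\[
W(w,p)+\sum_{n\geq1}L_n(w,w_1,\dots,w_n,p),
\]
in which $L_n$ is a polynomial of differential degree $n$ with coefficients holomorphic on $U$.
\end{thm}

Condition~\eqref{norm} says that each critical point contributes to the metric according to the Landau--Ginzburg formula $\res W_\alpha W_\beta\,dp/W_p$. Appendix~\ref{app} shows that $L_1$ has a pole at a simple critical point where it fails.

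\begin{rmk}
The operators are formal in $\e$ and in general have infinite order. We make no claim at degenerate or non-admissible critical points. We also do not compare $G_n$, $n\ge2$, with the potentials of~\cite{ABB}, or interpret it on a moduli space.
\end{rmk}

\noindent{\bf Organization of the paper}\ \
Section~\ref{sec2} collects what we need about the closed theory. Proposition~\ref{prp-reg}, Theorem~\ref{thm-main} and Corollary~\ref{cor-lax} are proved in Section~\ref{sec3}. Sections~\ref{sec4} and~\ref{sec5} are devoted to Theorems~\ref{thm-open} and~\ref{thm-global}. The first correction to the superpotential is computed in Appendix~\ref{app}.

\section{A brief review of the closed theory}\label{sec2}

The coefficient of $t^{\alpha_1}_{a_1}\cdots t^{\alpha_n}_{a_n}$ in $\mathcal F_g$ vanishes for $\sum a_k>3g-3+n$. Hence each homogeneous component of $F$, as a series in the times and $\e$, is a polynomial. Put $v=w|_{\e=0}$. The string equation
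\beq\label{string}
\mathsf SF=\tfrac12\eta_{\alpha\beta}t^\alpha_0t^\beta_0,\qquad \mathsf S:=\p_x-\sum_it^{i^+}\p_i,
\eeq
implies that $v=t_0$ when $t_{\geq1}=0$, and that
\beq\label{jets}
\p_x^kv^\alpha=\delta_{k,1}\delta^\alpha_1+t^\alpha_k+O(t^2).
\eeq
So the jets of $v$ of order at most $k$, restricted to $t_{>k}=0$, form a system of formal coordinates.

Let $\Omega^0_{ij}(v)$ be the part of $\Omega_{ij}$ of differential degree zero. It vanishes at $v=0$, and $\p\Omega^0_{\alpha\gamma}/\p v^\beta=c_{\alpha\beta\gamma}$. For closed indices we have the genus zero relations~\cite{DZ}
\beq\label{ctrr}
d\Omega^0_{i^+j}=\Omega^0_{i\mu}\eta^{\mu\nu}d\Omega^0_{\nu j},\qquad
\Omega^0_{i^+j}+\Omega^0_{ij^+}=\Omega^0_{i\mu}\eta^{\mu\nu}\Omega^0_{\nu j}.
\eeq

\begin{lem}\label{lem-conv}
The evaluation~\eqref{eval} is injective on $\cR$. Each monomial of $\cR$ occurs in only finitely many $\Omega_{ij}$.
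\end{lem}

\begin{prf}
If $b\neq0$, then the lowest power of $\e$ in its evaluation is given by the component of lowest differential degree, evaluated on the jets of $v$. It is nonzero by~\eqref{jets}.

Each Taylor coefficient of the evaluation of $b$ is a finite linear combination of coefficients of $b$. By injectivity and duality, each coefficient of $b$ is in turn a finite linear combination of Taylor coefficients of its evaluation. A given Taylor coefficient of $F_{ij}$ vanishes for all but finitely many $(i,j)$.
\end{prf}

Let $\TT$ be the ring of sums $\sum_{n\geq0}y_n$, where $y_n$ is a Laurent series in $z$ whose coefficients are homogeneous polynomials of degree $n$ in the times and $\e$. It is given the product of the $z$-adic topologies. Both $F$ and $\e\log\psi$ lie in $\TT$. We treat $\tau$ and $\psi$ as generators of free modules of rank one over $\TT[\e^{-1}]$, on which derivations act through the logarithms. Put
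\beq\label{chi}
\chi_i:=\frac{D_i\psi}{\psi}=\xi_i+\frac1\e\bigl(F_i(t+\e\kappa)-F_i(t)\bigr)\in\TT,\qquad \chi:=\chi_{1,0}.
\eeq
The component of degree zero of $\chi$ is $f_1\in z\CC[[z]]$. In the component of degree $n$ of $D^k\psi/\psi=(D+\chi)^k1$, all but at most $2n$ of the $k$ factors contribute $f_1$. Therefore
\beq\label{tozero}
D^k\psi/\psi\to0\quad\text{in }\TT\quad(k\to\infty),
\eeq
and $\cD$ acts on $\TT[\e^{-1}]\psi$.

Now let the CohFT be semisimple. Choose an orthonormal basis $\phi_1,\dots,\phi_N$ of multiples of idempotents, write $e_1=\sum_kA_k^{-1}\phi_k$, and let $\bar t^k_a$ be the corresponding times. The partition function of the topological part is
\[
\tau_{\rm top}=\prod_{k=1}^N\tau_{\rm WK}(A_k\bar t^k,A_k\e),
\]
where $\tau_{\rm WK}$ is the Witten--Kontsevich tau-function. The Givental--Teleman theorem~\cite{G1,T} states that $\tau=e^{X}\tau_{\rm top}$, where
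\beq\label{X}
X=\sum_{i,n}M^n_i\,\tilde t^{\,i}\,\p_n+\frac{\e^2}2\sum_{j,k}K^{jk}\p_j\p_k,\qquad \tilde t^{\,i}=t^i-\delta^i_{(1,1)} .
\eeq
Here $\log R=r=\sum_{\ell\geq1}r_\ell\zeta^\ell$ satisfies $(r_\ell)^\beta_\nu\eta^{\nu\mu}=(-1)^{\ell+1}(r_\ell)^\mu_\nu\eta^{\nu\beta}$, and the nonzero coefficients of $X$ are
\beq\label{typeI}
M^{(\mu,a+\ell)}_{(\nu,a)}=-(r_\ell)^\mu_\nu,\qquad K^{(\mu,a),(\beta,b)}=(-1)^b(r_{a+b+1})^\mu_\nu\,\eta^{\nu\beta}.
\eeq
This is the convention of~\cite{PPZ}. The function $e^{\theta X}\tau_{\rm top}$ is the partition function of a CohFT with unit, and the Taylor coefficients of its potential are polynomials in $\theta$.

For $\tau_{\rm top}$ and the ramified datum $f_\alpha=z\,\eta(\phi_k,e_\alpha)$, formula~\eqref{psi} is Sato's formula for the wave function of the $k$th copy of the KdV hierarchy. By the Witten--Kontsevich theorem~\cite{K,W} and the Sato theory~\cite{Di}, equations~\eqref{lin} hold with
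\beq\label{seed}
L=\tfrac12A_k^2D^2+A_k\,\eta(\phi_k,w),\quad
B_{\alpha,a}=\eta(\phi_k,e_\alpha)\frac{\bigl((2L)^{a+\frac12}\bigr)_+}{(2a+1)!!},\quad
B_{0,a}=\frac{L^{a+1}}{(a+1)!},
\eeq
where $(2L)^{1/2}=A_kD+\cdots$. Define
\[
\omega_{\alpha,a}=2a+1,\qquad \omega_{0,a}=2a+2 .
\]
In this case $B_i$ and $\Omega_{ij}$ are homogeneous, of weights $\omega_i$ and $\omega_i+\omega_j$.

\section{Proofs of Proposition~\ref{prp-reg}, Theorem~\ref{thm-main} and Corollary~\ref{cor-lax}}\label{sec3}

We begin with the dispersionless limit. By~\eqref{chi}, $\chi_i|_{\e=0}=\cP_i(v,z)$, where
\[
\cP_i(v,z):=\xi_i+\sum_j\kappa^j\,\Omega^0_{ij}(v)\in\CC((z))[[v]].
\]
We write $p(v,z):=\cP_1(v,z)$. Note that $\cP_\alpha(0,z)=f_\alpha$.

\begin{lem}\label{lem-gm}
With $d$ denoting the differential in $(v,z)$, we have
\begin{align}
&\frac{\p\cP_\alpha}{\p v^\beta}=-c^\gamma_{\alpha\beta}\,\p_\lambda\cP_\gamma,\label{gm}\\
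&d\cP_{i^+}=\Omega^0_{i\mu}\eta^{\mu\nu}\,d\cP_\nu+\cP_i\,d\lambda .\label{ptrr}
\end{align}
\end{lem}

\begin{prf}
By~\eqref{xikappa}, $\p_\lambda\xi_{i^+}=\xi_i$, $\p_\lambda\kappa^j=-\kappa^{j^+}$ and $\p_\lambda f_\nu=-\eta_{\nu\mu}\kappa^\mu$. Hence
\beq\label{dP}
-\p_\lambda\cP_\nu=\eta_{\nu\mu}\kappa^\mu+\sum_j\kappa^{j^+}\Omega^0_{\nu j}.
\eeq
The first relation in~\eqref{ctrr} gives $\p\Omega^0_{\alpha j^+}/\p v^\beta=c^\gamma_{\alpha\beta}\Omega^0_{\gamma j}$, and~\eqref{gm} follows. The same relation gives the $dv$-part of~\eqref{ptrr}. By~\eqref{dP} and the second relation in~\eqref{ctrr},
\[
\p_\lambda\cP_{i^+}-\Omega^0_{i\mu}\eta^{\mu\nu}\p_\lambda\cP_\nu
=\xi_i+\sum_j\kappa^{j^+}\Omega^0_{ij^+}+\kappa^\mu\Omega^0_{i\mu}=\cP_i .
\]
For a boundary index, \eqref{ptrr} is immediate.
\end{prf}

\begin{lem}\label{lem-inj}
The substitution $p\mapsto p(v,z)$ is injective on $\CC[[v,p]]$. If $B\in\cD$ and $B\psi=0$, then $B=0$.
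\end{lem}

\begin{prf}
For the first claim, take the component of lowest degree in $v$ and use that $p(0,z)=f_1$ is a coordinate at $z=0$. For the second, let $b(w,w_1,\dots,p)$ be the component of $B$ of lowest differential degree $n$, with $D$ replaced by $p$. The coefficient of $\e^n$ in $B\psi/\psi$ is $b(v,v_x,\dots,p(v,z))$. By~\eqref{jets} and the first claim, it vanishes only if $b=0$.
\end{prf}

Lemma~\ref{lem-inj} gives the uniqueness in Proposition~\ref{prp-reg} and in Theorem~\ref{thm-main}.

\medskip

\begin{prfn}{Proposition~\ref{prp-reg}}
For a regular datum all $\kappa^j$ lie in $\CC[[z]]$. By Lemma~\ref{lem-conv}, $\delta=\sum_j\kappa^j\delta_j$ is a well-defined derivation of $\cR[[z]]$. It raises the differential degree. Taylor's formula applied to~\eqref{chi} gives
\[
\chi_i=\xi_i+\sum_{k\geq1}\frac1{k!}\,\delta^{k-1}\Bigl(\sum_j\kappa^j\Omega_{ij}\Bigr)\in\cR[[z]] .
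\]
Since $\chi$ has no constant term, there is a map
\[
\cD\to\cR[[z]],\qquad \sum_kb_kD^k\mapsto\sum_kb_k\,(D+\chi)^k1 ,
\]
which after evaluation is $B\mapsto B\psi/\psi$. It preserves the complete filtration by differential degree. On the graded pieces it is induced by the substitution $p\mapsto p(w,z)$, an isomorphism from $\CC[[w,p]]$ to $\CC[[w,z]]$. So the map is bijective, and we take for $B_i$ the preimage of $\chi_i$.
\end{prfn}

For Theorem~\ref{thm-main} we join the given pair $(\tau,f)$ to the KdV pair of Section~\ref{sec2} by two one-parameter families $(\tau_\theta,f_\theta)$. It is convenient to adjoin a boundary variable $s_{-1}$ to~\eqref{psi}, with
\[
\xi_{0,-1}=1,\qquad B_{0,-1}=1,\qquad \omega_{0,-1}=0 .
\]
A dot denotes $\p/\p\theta$, and the ground ring is $\CC[\theta]$ until the end of the proof of Lemma~\ref{lem-def}.

\begin{itemize}
\item[(I)] $X$ is given by~\eqref{X} and~\eqref{typeI}, $\tau_\theta=e^{\theta X}\tau_{\rm top}$, and $\dot f_\nu=-\sum_{\ell}(r_\ell)^\mu_\nu\,\p_\lambda^{-\ell}f_\mu$.
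\item[(II)] $\tau_\theta$ is constant, and $\dot f=\sum_{\ell\geq0}h_\ell\,\lambda^{\ell+1}/(\ell+1)!$ for arbitrary covectors $h_\ell$. Here $X$ is given by~\eqref{X} with $K$ symmetric and with the nonzero coefficients
\[
M^{(0,a+\ell)}_{(\nu,a)}=h_{\ell,\nu},\qquad K^{(0,a),(\beta,b)}=(-1)^{b+1}\eta^{\beta\nu}h_{a+b+1,\nu}\quad(a\geq-1,\ b\geq0).
\]
\end{itemize}
In both cases $\dot\tau=X\tau$, and
\beq\label{raise}
M^n_i\neq0\ \Rightarrow\ \omega_n>\omega_i,\qquad K^{jk}\neq0\ \Rightarrow\ \omega_j+\omega_k>0 .
\eeq
The next lemma is the infinitesimal form of the conjugation of a vertex operator by $e^{\theta X}$; compare~\cite{G2,YZ}.

\begin{lem}\label{lem-conj}
In both cases $(\p_\theta-X)(\tau\psi)=\gamma\,\tau\psi$, where $\gamma$ does not depend on the times.
\end{lem}

\begin{prf}
Moving the exponential factor and the shift in~\eqref{psi} through $X$, we find that $e^{-\sum\xi_it^i/\e}X(\tau\psi)$ equals
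\[
X\tau+\Bigl(\frac1\e\sum M^n_i\tilde t^{\,i}\xi_n+\frac12\sum K^{jk}\xi_j\xi_k\Bigr)\tau
+\e\sum_k\Bigl(\sum_jK^{jk}\xi_j-\sum_iM^k_i\kappa^i\Bigr)\p_k\tau ,
\]
where $\tau$, $X\tau$ and $\p_k\tau$ are evaluated at $t+\e\kappa$. It therefore suffices to check that
\beq\label{dots}
\dot\xi_i=\sum_nM^n_i\xi_n\quad\text{for all }i,\qquad
\dot\kappa^k=\sum_jK^{jk}\xi_j-\sum_iM^k_i\kappa^i\quad\text{for closed }k .
\eeq
The first equation is clear in both cases. In case (I),
\[
\dot\kappa^{\beta,b}=(-1)^b\sum_\ell(r_\ell)^\mu_\nu\,\eta^{\nu\beta}\,\p_\lambda^{\,b+1-\ell}f_\mu .
\]
The terms with $\ell>b$ add up to the first sum in the second equation of~\eqref{dots}. By the symmetry of $r_\ell$, those with $\ell\leq b$ add up to $\sum_\ell(r_\ell)^\beta_\nu\kappa^{\nu,b-\ell}$, which is the remaining term. In case (II),
\[
\dot\kappa^{\beta,b}=(-1)^{b+1}\eta^{\beta\nu}\sum_{\ell\geq b}h_{\ell,\nu}\,\frac{\lambda^{\ell-b}}{(\ell-b)!}=\sum_jK^{j,(\beta,b)}\xi_j ,
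\]
and $M^k_i=0$ for closed $k$.
\end{prf}

Call a collection $(\Omega_{ij},B_i)$ of elements of $\cR$ and $\cD$ \emph{balanced} if all terms of $\Omega_{ij}$ have weight at least $\omega_i+\omega_j$, all terms of $B_i$ have weight at least $\omega_i$, and $\Omega_{ij}=0$ whenever $i$ or $j$ is a boundary index.

\begin{lem}\label{lem-def}
Consider a family of type {\rm(I)} or {\rm(II)}. If~\eqref{omega} and~\eqref{lin} hold at $\theta=0$ with a balanced collection, then they hold at $\theta=1$ with a balanced collection.
\end{lem}

\begin{prf}
\emph{Step 1: exact identities.} The $\theta$-derivatives of $F$ and $\psi$ contain the first derivatives $F_j$, which are not differential polynomials. We collect these terms in the vector field
\[
Y=\sum_{i,n}M^n_i\tilde t^{\,i}\p_n+\sum_{j,n}K^{jn}F_j\p_n .
\]
Put $\nabla=\p_\theta-Y$ on functions and $\nabla=\p_\theta-Y-\gamma$ on multiples of $\psi$. From $\dot\tau=X\tau$ we get
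\[
\dot F=\sum M^n_i\tilde t^{\,i}F_n+\tfrac12\sum K^{jk}\bigl(F_jF_k+\e^2F_{jk}\bigr).
\]
Differentiating this twice, and using Lemma~\ref{lem-conj} for $\psi$, we obtain
\begin{align}
\nabla F_{il}&=\sum_n\bigl(M^n_iF_{nl}+M^n_lF_{ni}\bigr)+\sum_{j,k}K^{jk}\bigl(F_{ij}F_{lk}+\tfrac12D_iD_lF_{jk}\bigr),\label{ex1}\\
\nabla\psi&=\tfrac12\sum_{j,k}K^{jk}D_jD_k\psi,\label{ex2}\\
[\nabla,D_i]&=\sum_n\Bigl(M^n_i+\sum_jK^{jn}F_{ij}\Bigr)D_n .\label{ex3}
\end{align}
No first derivatives of $F$ remain on the right.

\emph{Step 2: the deformation equations.} Take any balanced collection, not assumed to satisfy any equations. Define $\delta_i$ from $\Omega$ as in the Introduction, and put
\begin{align*}
\cT_i(B)&=\delta_iB+B\circ B_i,\qquad Y^n_i=M^n_i+\sum_jK^{jn}\Omega_{ij},\\
Q_{il}&=\sum_n\bigl(M^n_i\Omega_{nl}+M^n_l\Omega_{ni}\bigr)+\sum_{j,k}K^{jk}\bigl(\Omega_{ij}\Omega_{lk}+\tfrac12\delta_i\delta_l\Omega_{jk}\bigr).
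\end{align*}
Define a continuous derivation $\rho$ of $\cR$ and a continuous linear map $\cN:\cD\to\cD$ by
\begin{align*}
&\rho(w^\alpha_0)=\eta^{\alpha\mu}Q_{1\mu},&&\rho(w^\alpha_{k+1})=\rho(w^\alpha_k)'+\sum_nY^n_1\,\delta_nw^\alpha_k,\\
&\cN(1)=\tfrac12\sum_{j,k}K^{jk}\cT_j\cT_k(1),&&\cN(D^{k+1})=D\circ\cN(D^k)+\sum_nY^n_1\,\cT_n(D^k),
\end{align*}
and $\cN(bD^k)=\rho(b)D^k+b\,\cN(D^k)$ for $b\in\cR$. Consider the system
\beq\label{ode}
\dot\Omega_{il}=Q_{il}-\rho(\Omega_{il}),\qquad
\dot B_i=\cT_i\,\cN(1)+\sum_nY^n_iB_n-\cN(B_i).
\eeq

\emph{Step 3: solving~\eqref{ode}.} The operations $\delta_i$ and $\cT_i$ raise weights by at least $\omega_i$. Hence all the sums in Step~2 converge, and by~\eqref{raise} both $\rho$ and $\cN$ raise weights by at least one.

Define the \emph{excess} of a term of $\Omega_{il}$ or $B_i$ as its weight minus $\omega_i+\omega_l$ or $\omega_i$. Every term on the right of~\eqref{ode} contains a coefficient of $M$ or $K$. By~\eqref{raise}, the terms of excess $m$ on the right therefore depend only on the terms of the collection of excess less than $m$. Integrating in $\theta$, one excess after another, we obtain a balanced solution with the given initial value. All its coefficients are polynomials in $\theta$.

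\emph{Step 4: the solution satisfies~\eqref{omega} and~\eqref{lin}.} Suppose that it does so modulo $\theta^m$; this is true for $m=1$. Let $b\in\cR$ and $B\in\cD$ have coefficients in $\CC[\theta]$. Modulo $\theta^m$ we have $D_ib=\delta_ib$ and $D_i(B\psi)=\cT_i(B)\psi$. So, modulo $\theta^m$, the identities~\eqref{ex1}--\eqref{ex3} become
\[
\nabla F_{il}=Q_{il},\qquad \nabla\psi=\cN(1)\psi,\qquad [\nabla,D_i]=\sum_nY^n_iD_n .
\]
By induction on the number of $x$-derivatives it follows that, modulo $\theta^m$,
\[
\nabla b=\dot b+\rho(b),\qquad \nabla(B\psi)=\bigl(\dot B+\cN(B)\bigr)\psi,\qquad
\nabla(D_i\psi)=\Bigl(\cT_i\,\cN(1)+\sum_nY^n_iB_n\Bigr)\psi .
\]
Here $\dot b$ and $\dot B$ refer to the explicit dependence on $\theta$. No congruence has been differentiated in $\theta$ in deriving these formulae.

By~\eqref{ode}, $\nabla$ annihilates $F_{il}-\Omega_{il}$ and $D_i\psi-B_i\psi$ modulo $\theta^m$. These differences are divisible by $\theta^m$, and $\nabla-\p_\theta$ commutes with $\theta$. So they are divisible by $\theta^{m+1}$. By induction they vanish. Their coefficients are polynomials in $\theta$, and we may put $\theta=1$.
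\end{prf}

\begin{prfn}{Theorem~\ref{thm-main}}
Choose the basis of Section~\ref{sec2} so that $\phi=\phi_k$ in~\eqref{adm}. For $\tau_{\rm top}$ and $f_\alpha=z\,\eta(\phi,e_\alpha)$, equations~\eqref{omega} and~\eqref{lin} hold with a balanced collection, by~\eqref{seed}. Since $\p_\lambda^{-\ell}z=z^{2\ell+1}/(2\ell+1)!!$, the family (I) starting from this pair reaches, at $\theta=1$, the function $\tau$ and the datum~\eqref{adm}. The even part of $f$ is a power series in $\lambda$ without constant term, so it can be added by a family of type (II). Apply Lemma~\ref{lem-def} to each of the two families.
\end{prfn}

\begin{prfn}{Corollary~\ref{cor-lax}}
Since $D_iD_j\psi=(\delta_iB_j+B_jB_i)\psi$ is symmetric in $i$ and $j$, Lemma~\ref{lem-inj} gives the second equation in~\eqref{lax}. The first is the case $j=(0,0)$.

Put $W=\sigma(L)$. Then $W(v,p(v,z))=\lambda$. Differentiating this identity and using~\eqref{gm} with $\alpha=1$, we get
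\beq\label{Walpha}
W_p\,\p_\lambda p=1,\qquad W_\beta=\p_\lambda\cP_\beta/\p_\lambda p .
\eeq
So the series $W_\beta(0,p)$ are linearly independent when the $f_\beta$ are. Let $\delta$ be a continuous derivation of $\cR$ that commutes with $b\mapsto b'$ and annihilates $L$. If $\delta\ne0$, let $y^\beta$ be the components of the $\delta w^\beta$ of the lowest differential degree that occurs. Then $W_\beta(w,p)\,y^\beta=0$. Taking the lowest order in $w$ gives a contradiction. Hence the Lax equation determines $\delta_i$.

Finally, the components of the regular datum $f_\alpha=z^\alpha$ are linearly independent. So are those of the admissible datum with even part $\lambda^\alpha$.
\end{prfn}

\section{The open partition function}\label{sec4}

Put $\widetilde\psi=\psi/\psi|_{t=0}$. In $\widetilde\psi$ the coefficient of a monomial of degree $n$ in the times lies in $\e^{-n}\CC((z))[[\e]]$. For $\mathsf g\in\CC[z^{-1}][[\e]]$ the functional $\langle y\rangle=\res_{z=0}\mathsf g\,y\,dz/z$ is continuous on each of these spaces, and we apply it coefficientwise. The next two lemmas follow the arguments given for KdV in~\cite{B2,BeY,YZ}.

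\begin{lem}\label{lem-res}
There is a unique $\mathsf g$ such that $\langle\widetilde\psi\rangle=1$ on the $x$-axis. If $\Phi=y\widetilde\psi$, with $y\in\TT[\e^{-1}]$, solves~\eqref{lin}, then so does $\langle\Phi\rangle$. If in addition $\langle\Phi\rangle$ vanishes on the $x$-axis, then it vanishes identically.
\end{lem}

\begin{prf}
Let $\varphi_k=D^k\widetilde\psi|_{t=0}$. The condition on $\mathsf g=\sum_m\e^m\mathsf g_m$ is $\langle\varphi_k\rangle=\delta_{k,0}$ for all $k$. We have $\varphi_k\equiv f_1^k$ modulo $\e$, and $\varphi_k\to0$ by~\eqref{tozero}. At order $\e^m$ the condition therefore prescribes the numbers $\res\mathsf g_mf_1^k\,dz/z$ in terms of $\mathsf g_0,\dots,\mathsf g_{m-1}$, and only finitely many of these numbers are nonzero. As $f_1$ is a coordinate, they determine a unique $\mathsf g_m\in\CC[z^{-1}]$.

The second claim follows from~\eqref{tozero} and continuity, since $B_i$ does not depend on $z$. The third follows from~\eqref{lin} by induction on the degree in the times other than $x$.
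\end{prf}

\begin{lem}\label{lem-string}
We have $(\mathsf S-s/\e)\widetilde\psi=(\beta-\p_\lambda)\widetilde\psi$, where $\beta$ does not depend on the times.
\end{lem}

\begin{prf}
From~\eqref{xikappa},
\[
(\mathsf S+\p_\lambda)\sum_i\xi_it^i=f_1+t^\alpha_0\,\p_\lambda f_\alpha+s .
\]
From~\eqref{string} and $\p_\lambda\kappa^j=-\kappa^{j^+}$,
\[
(\mathsf S+\p_\lambda)\,\frac{F(t+\e\kappa)-F(t)}\e=\eta_{\alpha\beta}\,t^\alpha_0\kappa^\beta+\frac\e2\,\eta_{\alpha\beta}\kappa^\alpha\kappa^\beta .
\]
The terms containing $t^\alpha_0$ cancel in the sum. Dividing $\psi$ by $\psi|_{t=0}$ changes only $\beta$.
\end{prf}

\begin{prfn}{Theorem~\ref{thm-open}}
\emph{The symbols.} The equation $W(v,\hat p)=\lambda$ has a unique solution $\hat p\in\CC((z))[[v]]$ with $\hat p(0,z)=f_1$. Put $\hat\cP_\alpha=(\p F^o/\p v^\alpha)(v,\hat p)$. Then $\p_\lambda\hat\cP_\alpha=W_\alpha/W_p$, and~\eqref{owdvv} gives
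\[
\frac{\p\hat\cP_\alpha}{\p v^\beta}=\frac{\p^2F^o}{\p v^\alpha\p v^\beta}-\frac{W_\alpha W_\beta}{W_p}=-c^\gamma_{\alpha\beta}\,\p_\lambda\hat\cP_\gamma .
\]
A solution of~\eqref{gm} is determined by its value at $v=0$. Hence $\hat\cP_\alpha=\cP_\alpha$, and in particular $\hat p=p$. Write $b_i=\sigma(B_i)$. At $\e=0$, equation~\eqref{lin} reads $b_i(v,p(v,z))=\cP_i$. Lemma~\ref{lem-inj} now gives $\sigma(L)=W$ and $b_\alpha=\p F^o/\p v^\alpha$.

\emph{The form of $\Psi$.} Lemma~\ref{lem-res} provides $\mathsf g$ and the linear equations for $\Psi=\langle\widetilde\psi\rangle$. Put $G=\e\log\Psi$. It vanishes on the $x$-axis. If $B_i=\sum_kb_{i,k}D^k$, then
\beq\label{nonlin}
\p_iG=\sum_kb_{i,k}\,(\e\p_x+\p_xG)^k1 .
\eeq
By induction on the degree in the times other than $x$, the series $G$ contains no negative powers of $\e$.

\emph{The string equation.} The function $(\beta-\p_\lambda)\widetilde\psi$ solves~\eqref{lin}. By Lemmas~\ref{lem-string} and~\ref{lem-res}, so does $(\mathsf S-s/\e)\Psi$. On the $x$-axis the latter equals $\p_x1=0$, so it vanishes identically. This is~\eqref{ostring}.

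\emph{Genus zero.} Put $\varphi=\p_xG_0$. At $\e=0$, equation~\eqref{nonlin} gives $\p_iG_0=b_i(v,\varphi)$. For $t^*_{\geq1}=0$ we have $v=t_0$ and, by~\eqref{ostring}, $\varphi=s$. So the restriction of $G_0$ has the same differential as $F^o$.

Fix $i$. For a family $y=(y_j)$ write
\[
[y]=y_{i^+}-\Omega^0_{i\mu}\eta^{\mu\nu}y_\nu-b_i\,y_{0,0}.
\]
By Lemma~\ref{lem-inj}, equation~\eqref{ptrr} says that $[db]=0$ as a one-form in $(v,p)$. This is~\eqref{trr0}.

\emph{Genus one.} Let $w^\alpha_1\,b^1_{j,\alpha}(w,p)$ be the part of $B_j$ of differential degree one. Since $w=v+O(\e^2)$, the order $\e$ of~\eqref{nonlin} is
\beq\label{order1}
\p_jG_1=\p_pb_j\,\p_xG_1+\tfrac12\p_p^2b_j\,\varphi_x+b^1_{j,\alpha}v^\alpha_x .
\eeq
From $[\p_pb]=0$ we get $[\p_p^2b]=W_p\,\p_pb_i$. Therefore
\beq\label{bracket}
[\p G_1]=\tfrac12\,\p_pb_i\,W_p\,\varphi_x+[b^1_\alpha]\,v^\alpha_x .
\eeq
The same computation applies to $\psi$. In that case $\varphi$ is replaced by $p(v,z)$, and $G_1$ by
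\beq\label{S1}
S_1=\tfrac12\sum_{j,k}\kappa^j\kappa^k\,\Omega^0_{jk}(v).
\eeq
This depends on the times only through $v$, so $[\p S_1]=0$ by~\eqref{ctrr}. Also $W_p\,\p_xp=-W_\alpha v^\alpha_x$. Hence $[b^1_\alpha]=\frac12W_\alpha\,\p_pb_i$, as power series in $(v,p)$. Substituting this in~\eqref{bracket}, we find
\[
[\p G_1]=\tfrac12\,\p_pb_i\;\p_x\bigl(W(v,\varphi)\bigr)=\tfrac12\,\p_pb_i\;\p_s\varphi=\tfrac12\,\p_s\p_iG_0 ,
\]
which is~\eqref{trr1}.
\end{prfn}

\begin{rmk}\label{rmk-gauge}
A solution of~\eqref{trr1} is determined by its restriction to $t^*_{\geq1}=0$, and $v$ and $\varphi$ solve the corresponding homogeneous equations. So every solution has the form $G_1+H(v,\varphi)$. Take $P\in\cD$ with symbol $e^H$. Then $P$ is invertible, $P\Psi$ has the same $G_0$ and this genus one term, and $P\Psi$ solves~\eqref{lin} with the operators $(\delta_iP+PB_i)P^{-1}$.
\end{rmk}

\section{The Lax operator of a conformal Frobenius manifold}\label{sec5}

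We use two facts about the homogeneous CohFT at a point $v_0\in M$. First, with $\mu={\rm diag}(q_\alpha-d/2)$, its $R$-matrix is determined by the recursion $[R_{\ell+1},\cU]=(\ell+\mu)R_\ell$~\cite{T,PPZ}. For the inverse series this reads
\beq\label{Rrec}
[\widetilde R_{\ell+1},\cU]=\widetilde R_\ell\,(\ell-\mu).
\eeq
Second, for $g\geq1$ one has $\p_x\mathcal F_g=H_g(v_0+v,v_x,v_{xx},\dots)$, where $H_g$ does not depend on $v_0$. It is a polynomial in $v_x,v_{xx},\dots$ and $1/\Delta$, with coefficients holomorphic on $M$. Here $\Delta$ is the determinant of multiplication by $v_x$. See~\cite{DZ,BPS}.

\begin{lem}\label{lem-adm}
Under the assumptions of Theorem~\ref{thm-global}, the datum of $F^o$ at a point where $W_p=0$ is ramified and admissible.
\end{lem}

\begin{prf}
At such a point, \eqref{owdvv} and $W_1=1$ show that $e_\alpha\mapsto W_\alpha$ is a character of the Frobenius algebra. It therefore equals $A\,\eta(\phi,\cdot)$, with $\phi$ a normalized multiple of an idempotent and $A\neq0$. By~\eqref{norm}, $W_{pp}=A^2\neq0$, so the datum is ramified. Write
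\[
f^{\rm odd}=\sum_{\ell\geq0}\rho_\ell\,\frac{z^{2\ell+1}}{(2\ell+1)!!}
\]
with covectors $\rho_\ell$. Since $dz/dp=\pm A$ at the base point, we have $\rho_0=\eta(\phi,\cdot)$ after a possible change of the sign of $\phi$.

By~\eqref{homog}, $\widetilde EW=W+{\rm const}$. The value of $\widetilde EW$ at our point is $u=W_\alpha E^\alpha$, the eigenvalue of $\cU$ on $\phi$. Hence $\widetilde E=E+(\lambda+u)\p_\lambda$ in the variables $(v,\lambda)$. Differentiating~\eqref{homog} in $v^\alpha$ and using~\eqref{gm}, which holds for $\hat\cP_\alpha$, we obtain
\[
\p_\lambda f\circ(\lambda+u-\cU)=f\circ\bigl(\mu+\tfrac12\bigr)+{\rm const}.
\]
The odd part of this equation is
\[
\rho_{\ell+1}\circ(\cU-u)=\rho_\ell\circ(\ell-\mu),\qquad\ell\geq0 .
\]
By~\eqref{Rrec}, the covectors $\eta(\phi,\widetilde R_\ell\,\cdot)$ obey the same recursion, and they have the same initial term.

Suppose that the two sequences differ, and let $\rho$ be their first nonzero difference, occurring at $\ell\geq1$. Then $\rho\circ(\cU-u)=0$, so $\rho$ is a multiple of $\eta(\phi,\cdot)$. Apply the next equation of the recursion to $\phi$. As $\mu$ is skew-symmetric, this gives $\ell\rho(\phi)=0$, a contradiction.
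\end{prf}

\begin{prfn}{Theorem~\ref{thm-global}}
By Lemma~\ref{lem-adm}, Theorem~\ref{thm-open} applies at every point of $U$. In this proof we undo the translations by $v_0$, $p_0$ and $W(v_0,p_0)$.

Let $\mathcal H$ be the ring of polynomials in $v_x,v_{xx},\dots,1/\Delta,1/W_p$ with coefficients holomorphic on $U$. At each base point, the substitution $v=v(t)$, $p=p(v,z)$ maps it to $\CC((z))[[t]]$. This substitution is injective on germs, by~\eqref{jets} and Lemma~\ref{lem-inj}. The derivations $\p_x$ and $\mathsf D=\sum_j\kappa^j\p_j$ commute and annihilate $W=\lambda$, and
\[
\mathsf Dv^\alpha=\eta^{\alpha\mu}\,\p_x\frac{\p F^o}{\p v^\mu}.
\]
They are therefore induced by derivations of $\mathcal H$ that do not depend on the base point. By~\eqref{chi},
\[
\chi=p+\sum_{k\geq2}\frac{\e^{k-1}}{k!}\,\math{\mathsf D}^{k-1}p+\sum_{g\geq1}\e^{2g-1}\bigl(e^{\e\mathsf D}-1\bigr)H_g .
\]
Thus $\chi$ lies in $\mathcal H[[\e]]$ and is independent of the base point. The same is true of $w^\alpha=v^\alpha+\sum_{g\geq1}\e^{2g}\eta^{\alpha\mu}\p_\mu H_g$.

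Let $\ell(p)$ be a power series in $p-p_0$. Expanding it about the value $p=p(v,z)$, we have
\[
\frac{\ell(D)\psi}\psi=\sum_{m\geq0}\frac{\p_p^m\ell(p)}{m!}\,Q_m,\qquad Q_m=(D+\chi-y)^m1\big|_{y=p},
\]
where $y$ is treated as a constant by $D$. Here $Q_m\in\e^{\lceil m/2\rceil}\mathcal H[[\e]]$. Let $L_n$ be the component of $L$ of differential degree $n$, with $D$ replaced by $p$. The order $\e^n$ of $L\psi=\lambda\psi$ expresses $L_n(v,v_x,\dots,p)$ in terms of $W,L_1,\dots,L_{n-1}$, their partial derivatives, and elements of $\mathcal H$. This expression is the same at all base points. By induction, the series $L_n$ at the various base points are the expansions of a single element of $\mathcal H$.

Write this element as a fraction whose denominator is a power of $W_p\Delta$. By Proposition~\ref{prp-reg} and Theorem~\ref{thm-main}, at every point of $U$ the denominator divides the numerator in the ring of polynomials in the jets over formal power series in $(v-v_0,p-p_0)$. Formal power series are faithfully flat over convergent ones, so the quotient has convergent coefficients. Hence $L_n$ is a polynomial in the jets with coefficients holomorphic on $U$.
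\end{prfn}

\appendix

\section{The first correction to the superpotential}\label{app}

By~\eqref{ctrr} and~\eqref{dP},
\[
\sum_j\kappa^j\,d\Omega^0_{jk}=-\eta^{\mu\nu}\,\p_\lambda\cP_\nu\;d\Omega^0_{\mu k}.
\]
Together with~\eqref{gm} and~\eqref{Walpha}, this shows that the function~\eqref{S1} satisfies
\[
\frac{\p S_1}{\p v^\alpha}=\frac{c_\alpha^{\mu\nu}W_\mu W_\nu}{2W_p^2}.
\]
The order $\e$ of $L\psi=\lambda\psi$ is $W_p\,\p_xS_1+\frac12W_{pp}\,\p_xp+L_1=0$. Hence
\beq\label{L1}
L_1=\frac{W_{pp}W_\alpha-c_\alpha^{\mu\nu}W_\mu W_\nu}{2W_p}\;w^\alpha_1 .
\eeq
Where $W_p=0$, the numerator equals $W_\alpha\,(W_{pp}-\eta^{\mu\nu}W_\mu W_\nu)$. So $L_1$ is regular at a simple critical point exactly when~\eqref{norm} holds along the critical locus near that point.

The table lists~\eqref{L1} for the Frobenius manifolds $A_2$ and $\mathbb P^1$. The flat coordinates are $(y,u)$, with unit $\p_y$ and $\eta(\p_y,\p_y)=\eta(\p_u,\p_u)=0$.

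\begin{center}
\begin{tabular}{ccccc}
\toprule
 & $W$ & $\eta(\p_y,\p_u)$ & $\p_u\cdot\p_u$ & $L_1$\\
\midrule
$A_2$ & $p^3+up+y$ & $1/3$ & $-\frac u3\,\p_y$ & $u'/2$\\[2pt]
$\mathbb P^1$ & $e^p+y+e^{u-p}$ & $1$ & $e^u\,\p_y$ & $y'/2$\\
\bottomrule
\end{tabular}
\end{center}

In both cases the pole in~\eqref{L1} cancels. To this order we recover the Boussinesq operator $D^3+uD+\frac12u'+y$ and the Toda operator $e^D+y(x+\frac\e2)+e^ue^{-D}$.

\end{document}
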